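\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\la}{la}
\DeclareMathOperator{\cut}{cut}

\title{A Graphical Construction of the Optimal Bound in Alexander's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a link with a diagram of $c$ crossings is the closure of a braid word of length at most $256\,c^{3/2}$, and that the exponent $3/2$ cannot be lowered, even for knots. The bound given by Vogel's algorithm is quadratic. The examples are knots that carry a prescribed planar graph inside an invariant. Up to constant factors, the shortest braid word for such a knot is as long as the cheapest linear arrangement of its graph.
\end{abstract}

\subjclass[2020]{57K10, 20F36, 05C78}
\keywords{Knot, link, closed braid, graph, linear arrangement, branched cover, cup product}

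\maketitle

\section{Introduction}

This paper determines how many crossings it costs to put a link in closed braid form. Alexander \cite{Al} proved that every oriented link $L$ is a closed braid. Write $\beta(L)$ for the least length of a word in the Artin generators, on any number of strands, whose closure is $L$. Vogel \cite{Vo}, following Yamada \cite{Ya}, showed that a connected diagram with $c$ crossings and $s$ Seifert circles gives $\beta(L)\le c+(s-1)(s-2)$. This is quadratic in $c$. The problem is to find the true order of growth. We know of no earlier general upper bound of smaller order, and of no earlier family for which $\beta$ grows faster than linearly in the crossing number.

\bigbreak

We show that the order is $c^{3/2}$, both for links and for knots. The same order holds for plats. For diagrams of bounded treewidth the order is $c\log c$.

The lower bound follows an idea of Kauffman and Manturov \cite{KM}. In their extension of the Kuperberg bracket to virtual knots, a graph that admits no reduction survives in the value of the invariant. It must then be present in every diagram of the knot, so any cost of drawing the graph is also a cost of drawing the knot. This gave them a new proof of Manturov's theorem \cite{Ma} that the virtual crossing number can grow quadratically in the classical one.

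On classical knots their bracket reduces to a scalar, and so we need another invariant to hold the graph. We use a cup product form on the threefold branched cover. For every connected planar graph $\Gamma$ of degree at most four we build a knot $K_\Gamma$ whose form has one term for each edge of $\Gamma$. Any closed braid diagram of $K_\Gamma$ then yields an ordering of the vertices of $\Gamma$, and the total length of the edges in that ordering is at most a constant times the length of the braid.

\smallbreak

Section 2 collects what we need about braids, graph layouts and surgery. Section 3 proves the upper bound, constructs the knots $K_\Gamma$, and proves the main theorem and its corollaries. Section 4 discusses related work and some remaining questions.

\section{Basics of Closed Braids, Linear Arrangements and Borromean Surgery}

Here we fix notation and recall the known results that enter the proofs.

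\smallbreak
\noindent{\bf Closed Braids.}
We draw the closure of a word in $\sigma_1^{\pm1},\dots,\sigma_{b-1}^{\pm1}$ along $b$ concentric circles, numbered from the inside. The letters $\sigma_j^{\pm1}$ give the crossings between circles $j$ and $j+1$. They form the $j$-th {\it column}, and we write $k_j$ for their number. We put $k_0=k_b=0$. The length of the word is $\sum k_j$. If the closure is a knot, then $k_j\ge1$ for $0<j<b$.

\smallbreak
\noindent{\bf Linear Arrangements.}
Let $G$ be a graph with $n$ vertices. A bijection $\pi$ from the vertices to $\{1,\dots,n\}$ has {\it cost}
\[
\sum_{uv\in E(G)}|\pi(u)-\pi(v)|=\sum_{s=1}^{n}\cut(s),
\]
where $\cut(s)$ counts the edges joining the first $s$ vertices to the others. The least cost is denoted $\la(G)$; see the survey \cite{DPS}. We use two standard estimates.

First, if $G$ is planar and has degree at most four, then
\begin{equation}\label{planar}
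\la(G)\le 62\,n^{3/2}.
\end{equation}
By the theorem of Lipton and Tarjan \cite{LT}, the vertices split into sets $A,B,C$ with $|A|,|B|\le 2n/3$ and $|C|\le2\sqrt{2n}$, with no edge from $A$ to $B$. List $A$, then $C$, then $B$, ordering $A$ and $B$ inductively. The edges meeting $C$ cost at most $8\sqrt2\,n^{3/2}$, and $62\sqrt{2/3}+8\sqrt2<62$.

Second, the $\ell\times\ell$ square grid $Q_\ell$, with $\ell\ge2$, satisfies
\begin{equation}\label{grid}
\la(Q_\ell)\ge \ell^3/8.
\end{equation}
If $\cut(s)<\ell/2$, then fewer than $\ell/2$ rows and fewer than $\ell/2$ columns are cut. The uncut rows and columns all lie on one side, so the other side has fewer than $\ell^2/4$ vertices. Hence $\cut(s)\ge\ell/2$ whenever $\ell^2/4\le s\le3\ell^2/4$, and \eqref{grid} follows.

\smallbreak
\noindent{\bf The Cubic Form of a Knot.}
All homology and cohomology has coefficients in the field $\F$ with seven elements. The cube roots of unity in $\F$ are $1,2,4$. For a knot $K$, let $Y(K)$ be the threefold cyclic branched cover, and let $t$ generate its deck group. Then $H^1(Y(K))$ is the sum of the eigenspaces of $t^*$. Put
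\[
H(K)=\{x\in H^1(Y(K)) : t^*x=2x\},\qquad
\mu(x,y,z)=\langle x\cup y\cup z,[Y(K)]\rangle .
\]
Thus $\mu$ is an alternating trilinear form on $H(K)$.

Our building block is the stevedore knot $6_1$. Its Alexander module is cyclic, with polynomial $2t^2-5t+2$, which equals $2(t^2+t+1)$ over $\F$. Therefore
\[
H_1(Y(6_1))\cong\F[t]/(t^2+t+1),
\]
and $H(6_1)$ has dimension one. The knot bounds a Seifert surface made of a disc and two bands. Small circles around the bands have linking number zero with the knot, and their lifts generate $H_1(Y(6_1))$. So a generator of $H(6_1)$ is non-zero on the lifts of at least one of these circles. We fix such a circle and call it $\eta$.

\smallbreak
\noindent{\bf Borromean Surgery.}
A {\it Y-graph} in a $3$-manifold is a framed graph consisting of three loops joined by three legs to a common point. Its regular neighbourhood $N$ is a handlebody of genus three. {\it Borromean surgery} removes $N$ and glues it back by a certain homeomorphism $f$ of $\partial N$. We use the following properties \cite{Mat,Ha,GGP}.

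\begin{enumerate}
\item[(B1)] The map $f$ acts trivially on homology. Two copies of $N$ glued by $f$ form the $3$-torus, and the three loops are a basis of its first homology.
\item[(B2)] Suppose the loops are zero-framed and bound disjoint discs in $S^3$ whose interiors miss the Y-graph. Then the surgery returns $S^3$. Its effect is to draw the three bundles of strands that pierce the discs out along the legs and to tie them together in the pattern of the Borromean rings.
\end{enumerate}

\section{Construction of the Knots and the Main Estimate}

We begin with the upper bound. A diagram is regarded as a $4$-regular plane graph whose vertices are the crossings.

\smallbreak
\noindent{\bf Statement 1.}
{\it If an oriented link $L$ has a connected diagram $D$ with $c\ge1$ crossings, then $\beta(L)\le4\la(D)+8c$.}

\begin{proof}
Take the boundary of a thin neighbourhood of a spanning tree of $D$. It meets each edge outside the tree twice. Push a small finger of this curve across the midpoint of each edge of the tree. The result is a simple closed curve that meets every edge exactly twice. It cuts $D$ into $4c$ arcs: two through each crossing, and one in the middle of each edge. After an isotopy of the sphere, the curve is the $x$-axis of the $xy$-plane together with $\infty$.

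Let $\pi$ be an ordering of the crossings of least cost. Four arcs {\it belong} to a crossing $v$: the two arcs through $v$, and the middle arcs of the two edges directed out of $v$. Give them the heights $4\pi(v)-3,\dots,4\pi(v)$, with the overpassing arc higher than the underpassing arc. Raise each arc to its height $z$, and join consecutive arcs by a vertical segment above their common endpoint. The resulting link projects to $D$, so it is $L$.

Each arc $a$ now lies in a horizontal half-plane, bounded by a line in the plane $y=0$, whose interior meets no other part of $L$. We may therefore replace $a$ by three sides of a rectangle. The new arc runs parallel to the $y$-axis out to some $y=y_a\ne0$, then parallel to the $x$-axis, and then back to $y=0$. Choose the numbers $|y_a|$ to decrease strictly with height.

Call $a$ {\it leftward} if its middle side points in the negative $x$-direction. For each leftward arc take a large rectangle in the plane $y=y_a$ whose bottom side contains that middle side. Make the rectangles for lower arcs larger, so that their projections to the $xz$-plane are nested. Any other part of $L$ that meets the plane $y=y_a$ lies at a smaller height and misses the rectangle. Hence the middle side can be moved across the rectangle onto the rest of its boundary. Do this for every leftward arc.

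Now project to the $xz$-plane. We see horizontal segments pointing to the right, the original vertical segments, and nested return arcs without crossings. After the vertical segments are slanted slightly, this is a closed braid diagram.

A vertical segment has at most one crossing at each integer height strictly between its ends, and it has no other crossings. An edge of $D$ directed from $u$ to $v$ gives two vertical segments. The first joins two arcs belonging to $u$, and has at most $2$ crossings. The second has at most $4|\pi(u)-\pi(v)|+2$. Summing over the $2c$ edges gives the bound.
\end{proof}

We now construct the knots. Let $\Gamma$ be a connected simple plane graph of degree at most four, with vertex set $V$, edge set $E$, and $n=|V|\ge2$. Put a node at each vertex and at the midpoint of each edge, so that the nodes are indexed by $\alpha\in V\sqcup E$.

Start with the unknot that bounds a thin neighbourhood of a spanning tree of the subdivided graph. Near each node $\alpha$ tie a small copy of $6_1$ into this unknot, and let $\eta_\alpha$ be its copy of $\eta$. Call the resulting connected sum $K_0$.

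For each edge $e=vv'$ take a Y-graph whose loops are zero-framed parallel copies of $\eta_v,\eta_{v'},\eta_e$ and whose legs follow $e$. Choose these Y-graphs disjoint from one another, from $K_0$, and from the interiors of the small discs bounded by the loops. Borromean surgery on all of them turns $K_0$ into a knot in $S^3$, which we call $K_\Gamma$.

Since the degree is at most four, the choices can be made from a fixed finite list of local patterns. By (B2), the knot $K_\Gamma$ then has a connected diagram $D_\Gamma$ with the following shape. All crossings lie in small discs around the nodes, with a bounded number in each disc. The discs are joined along the half-edges of $\Gamma$ by bounded numbers of parallel strands. The bounds do not depend on $\Gamma$.

\smallbreak
\noindent{\bf Statement 2.}
{\it There are linear coordinates $(x_\alpha)_{\alpha\in V\sqcup E}$ on $H(K_\Gamma)$, and non-zero constants $\lambda_e\in\F$, such that}
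\begin{equation}\label{form}
\mu(x,y,z)=\sum_{e=vv'}\lambda_e\det
\begin{pmatrix}x_v&x_{v'}&x_e\\ y_v&y_{v'}&y_e\\ z_v&z_{v'}&z_e\end{pmatrix}.
\end{equation}

\begin{proof}
The cover $Y(K_0)$ is an equivariant connected sum of copies of $Y(6_1)$. So $H(K_0)$ is a sum of lines, one for each node. The values $x_\alpha$ of a class $x$ on chosen lifts of the circles $\eta_\alpha$ are coordinates on it. The value of $x$ on any other lift of $\eta_\alpha$ is $x_\alpha$ times a fixed power of $2$. Classes from different summands have zero product, and every class of degree one has square zero. Thus $\mu$ vanishes on $H(K_0)$.

The loops of the Y-graphs have linking number zero with $K_0$, so each Y-graph has three disjoint lifts. By (B1) the surgeries preserve the homology of the knot exterior and the linking number homomorphism. Hence $Y(K_\Gamma)$ is obtained from $Y(K_0)$ by Borromean surgery on all the lifts. By (B1) and Mayer--Vietoris, the first cohomology groups of the two covers are equivariantly identified. Two classes correspond when they agree outside the surgery handlebodies.

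Three classes $x,y,z$ define maps from both covers to an Eilenberg--MacLane space $K(\F^3,1)$. These maps can be chosen to agree outside the handlebodies. The images of the two fundamental classes then differ by a sum of images of $3$-tori, one for each lifted Y-graph. On such a torus the triple product is, up to sign, the determinant of the values of $x,y,z$ on the three loops.

For one lift of the Y-graph of $e$, this is a fixed non-zero multiple of the determinant in \eqref{form}. Applying $t$ preserves the orientation and multiplies the determinant by $2^3=1$. So the three lifts contribute equally. Since $3\ne0$ in $\F$, their sum has the stated form.
\end{proof}

The form \eqref{form} is written in terms of the graph, but it is an invariant of the knot. We next see what an arbitrary closed braid diagram says about it.

\smallbreak
\noindent{\bf Statement 3.}
{\it Let a knot $K$ be the closure of a word on $b$ strands with column sizes $k_j$. Then $H(K)$ has subspaces
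\[
0=U_0\subseteq U_1\subseteq\dots\subseteq U_b=H(K),\qquad
H(K)=W_0\supseteq W_1\supseteq\dots\supseteq W_b=0
\]
with the following properties.
\begin{enumerate}
\item[(a)] $\mu(u,w,z)=0$ for all $u\in U_j$, $w\in W_j$ and $z\in H(K)$.
\item[(b)] For $i\le j$, the codimension of $U_i+W_j$ is at most $3(j-i+k_i+k_j)$.
\end{enumerate}}

\begin{proof}
For $0<j<b$ draw a closed curve between circles $j$ and $j+1$. Let it make a small inward detour at each crossing of column $j$, so that the crossing lies outside it. It meets the diagram in $2k_j$ points. Add one curve inside the whole diagram and one outside, for $j=0$ and $j=b$. Cap these curves above and below to obtain disjoint nested spheres $S_0,\dots,S_b$.

Let $Y_j^-$ and $Y_j^+$ be the preimages in $Y=Y(K)$ of the inner and outer balls bounded by $S_j$. Define
\[
U_j=\{x\in H(K):x|_{Y_j^+}=0\},\qquad W_j=\{x\in H(K):x|_{Y_j^-}=0\}.
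\]
The inclusions are clear. The values at $j=0$ and $j=b$ hold because $Y_0^-$ and $Y_b^+$ each consist of three balls.

Classes $u\in U_j$ and $w\in W_j$ come from $H^1(Y,Y_j^+)$ and $H^1(Y,Y_j^-)$. Their product comes from $H^2(Y,Y_j^+\cup Y_j^-)=0$. This proves (a).

For (b), let $Y_{ij}=Y_i^+\cap Y_j^-$. A class $x\in H(K)$ that vanishes on $Y_{ij}$ comes from
\[
H^1(Y,Y_{ij})\cong H^1(Y_i^-,\partial Y_i^-)\oplus H^1(Y_j^+,\partial Y_j^+).
\]
So $x=u+w$, where $u$ vanishes on $Y_i^+$ and $w$ vanishes on $Y_j^-$. Both sets are invariant under $t$, so we may replace $u$ and $w$ by their components in the eigenspace $H(K)$. Thus $x\in U_i+W_j$, and the codimension in (b) is at most $\dim H^1(Y_{ij})$.

Suppose $i<j$, and consider the part of the knot complement between $S_i$ and $S_j$. Its fundamental group is generated by the Wirtinger meridians of the part of the diagram between the two curves. Begin at a radial ray and go once around in the direction of the braid. There are $j-i$ strands at the start. Another $k_i$ enter through $S_i$, and $k_j$ enter through $S_j$. At each crossing the outgoing meridians are words in the incoming ones. Hence the group has $g=j-i+k_i+k_j$ generators. This also holds for $i=j$, when the region is a sphere with $2k_j$ punctures.

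If $g>0$, then $\pi_1(Y_{ij})$ is a quotient of a subgroup of index three, so it has at most $3g$ generators. If $g=0$, then $Y_{ij}$ consists of three spheres. In either case $\dim H^1(Y_{ij})\le3g$.
\end{proof}

The subspaces in Statement 3 have no reason to be spanned by coordinate vectors. The next statement shows that they nevertheless cut the graph. The {\it support} of a subspace of $\F^V$ is the set of vertices at which some vector of the subspace is non-zero.

\smallbreak
\noindent{\bf Statement 4.}
{\it Let $U,W\subseteq\F^V$ be subspaces such that
\begin{equation}\label{edge}
u_vw_{v'}=u_{v'}w_v\qquad\text{for all }u\in U,\ w\in W,\ vv'\in E.
\end{equation}
Let $A$ and $B$ be their supports, and let $r$ be the codimension of $U+W$. Then at most $4r$ edges leave $A$, and $|A\cap B|\le5r+1$.}

\begin{proof}
Put $Z=V\setminus(A\cup B)$. Every vector of $U+W$ vanishes on $Z$, so $|Z|\le r$.

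Let $vv'$ be an edge with $v\in A$ and $v'\notin A$, and choose $u\in U$ with $u_v\ne0$. Since $u_{v'}=0$, equation \eqref{edge} gives $w_{v'}=0$ for all $w\in W$. Hence $v'\in Z$. So every edge leaving $A$ ends in $Z$, and there are at most $4r$ of them.

In the same way every edge leaving $B$ ends in $Z$. Therefore $A\cap B$ is a union of components of $\Gamma-Z$, say $m$ of them. Since $\Gamma$ is connected, $m\le\max(4|Z|,1)\le4r+1$.

Let $vv'$ be an edge inside $A\cap B$. Choose $u^0\in U$ and $w^0\in W$ that are non-zero at $v$. By \eqref{edge} the ratios $u^0_{v'}/u^0_v$ and $w^0_{v'}/w^0_v$ have a common value $\rho$. By \eqref{edge} again, $x_{v'}=\rho x_v$ for every $x\in U$ and every $x\in W$. So on each of the $m$ components, a vector of $U+W$ is determined by a single coordinate. This gives $r\ge|A\cap B|-m$, and hence $|A\cap B|\le5r+1$.
\end{proof}

\begin{theorem}\label{main}
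There is an absolute constant $C$ such that, for every connected simple plane graph $\Gamma$ with $n\ge2$ vertices and degree at most four, the knot $K_\Gamma$ has a diagram with at most $Cn$ crossings and
\[
\frac{\la(\Gamma)}{111000}\le\beta(K_\Gamma)\le C\la(\Gamma).
\]
\end{theorem}

\begin{proof}
The diagram $D_\Gamma$ has $O(n)$ crossings. Assign each node disc to a vertex of $\Gamma$, giving the disc at the midpoint of an edge to one of its ends. List the crossings according to an optimal ordering of the vertices. Each vertex receives a bounded number of crossings, and each edge of $\Gamma$ is followed by a bounded number of strands. Hence $\la(D_\Gamma)=O(n+\la(\Gamma))$. Since $\la(\Gamma)\ge n-1$, Statement 1 gives the upper bound.

For the lower bound, take any word on $b$ strands with closure $K_\Gamma$, and let $\Lambda=\sum k_j$ be its length. The knot is non-trivial, so $b\le\Lambda+1\le2\Lambda$.

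\smallbreak
{\it From the braid to an ordering.}
Project the subspaces of Statement 3 to $\F^V$ by forgetting the coordinates $x_e$. Call the images $\bar U_j$ and $\bar W_j$, and their supports $A_j$ and $B_j$. Projection does not increase codimension, so the bound (b) holds for the images.

Apply (a) with $z$ equal to the coordinate vector of an edge $e=vv'$. By \eqref{form} we get $\lambda_e(u_vw_{v'}-u_{v'}w_v)=0$. So $\bar U_j$ and $\bar W_j$ satisfy \eqref{edge}, and Statement 4 applies with $r\le6k_j$. Thus at most $24k_j$ edges leave $A_j$, and $|A_j\cap B_j|\le30k_j+1$.

The sets $A_j$ increase from $A_0=\emptyset$ to $A_b=V$. Order $V$ so that each $A_j$ is an initial segment, and put $a_j=|A_j|$. Moving one vertex across a cut changes it by at most four edges, so
\begin{equation}\label{cut}
\cut(s)\le24k_i+4(s-a_i)\qquad\text{for }s\ge a_i.
\end{equation}

Let $i<j$. A vertex of $A_j\setminus A_i$ lies either in $A_j\cap B_j$ or outside $A_i\cup B_j$. All vectors of $\bar U_i+\bar W_j$ vanish outside $A_i\cup B_j$, so by (b) there are at most $3(j-i+k_i+k_j)$ vertices of the second kind. Therefore
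\begin{equation}\label{speed}
a_j-a_i\le33(j-i+k_i+k_j).
\end{equation}
In particular, $n\le33b\le66\Lambda$.

\smallbreak
{\it The cost of the ordering.}
Fix an integer $h\ge1$, and call an index $j$ {\it light} if $k_j\le h$. The indices $0$ and $b$ are light. Let $i<j$ be consecutive light indices, and consider the positions $s$ with $a_i<s\le a_j$.

If $j-i\le h$, then \eqref{speed} gives $a_j-a_i\le99h$. By \eqref{cut}, all these positions have $\cut(s)\le420h$.

If $j-i>h$, then \eqref{speed} gives $a_j-a_i\le99(j-i)\le198(j-i-1)$. Here $j-i-1$ is the number of indices strictly between $i$ and $j$, none of which is light.

Adding over all consecutive pairs of light indices, we obtain
\[
\#\{s:\cut(s)>420h\}\le198\,\#\{j:k_j>h\}.
\]
Now sum over $h\ge1$. A position $s$ is counted on the left at least $\cut(s)/420-1$ times. An index $j$ is counted on the right at most $k_j$ times. Hence
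\[
\la(\Gamma)\le\sum_s\cut(s)\le420(198\Lambda+n)\le420\cdot264\,\Lambda<111000\,\Lambda.\qedhere
\]
\end{proof}

The theorem and Statement 1 together settle the problem of the Introduction.

\begin{corollary}\label{alex}
Every oriented link with a diagram of $c$ crossings satisfies $\beta(L)\le256\,c^{3/2}$. There is $\varepsilon>0$ such that, for all large $c$, some knot of crossing number at most $c$ has $\beta(K)\ge\varepsilon c^{3/2}$.
\end{corollary}

\begin{proof}
For a connected diagram with $c\ge1$, Statement 1 and \eqref{planar} give
\[
\beta(L)\le248c^{3/2}+8c\le256c^{3/2}.
\]
For a disconnected diagram, place the braids for its pieces side by side. A circle without crossings needs no letters.

For the second assertion take $\Gamma=Q_\ell$ with $\ell=\lfloor\sqrt{c/C}\rfloor$, and apply Theorem \ref{main} and \eqref{grid}.
\end{proof}

\begin{corollary}
Apart from the constants, Corollary \ref{alex} remains true when closed braids are replaced by plats.
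\end{corollary}

\begin{proof}
In the proof of Statement 1, treat the leftward arcs differently. Replace the middle side of each by a zigzag within a thin horizontal slab: it runs to the far right, then to the far left, and then right again to its endpoint. All turning points are now caps on adjacent strands at the far left and far right, so the projection is a plat. Each vertical segment has at most three crossings for each intermediate height and at most two at each end. The length is therefore at most $12\la(D)+40c$.

Conversely, take a plat of length $\Lambda$ for $K_\Gamma$. Draw the $j$-th curve in the proof of Statement 3 between positions $j$ and $j+1$, with the same detours, and close it around the first $j$ positions. It may meet two caps in addition. The proof goes through with $k_j+1$ in place of $k_j$ for $0<j<b$. The even columns of a plat for a knot are non-empty, so $b\le2\Lambda+2$, and the new numbers have sum at most $4\Lambda$. The proof of Theorem \ref{main} now gives $\la(\Gamma)\le444000\,\Lambda$.
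\end{proof}

\begin{corollary}
For each fixed $w$, a link with a diagram of $c$ crossings and treewidth at most $w$ has $\beta(L)=O(c\log c)$. If $w$ is large enough, this order is attained by knots.
\end{corollary}

\begin{proof}
In a graph of treewidth at most $w$ one can take $|C|\le w+1$ in the proof of \eqref{planar}. The same induction gives $\la(D)=O(c\log c)$, and Statement 1 applies.

If $\Gamma$ is a complete binary tree, then $D_\Gamma$ has bounded treewidth and $\la(\Gamma)$ has order $n\log n$ \cite{DPS}. Apply Theorem \ref{main}.
\end{proof}

\section{Remarks}

The two constructions have the following further properties.

\begin{enumerate}
\item The braid of Corollary \ref{alex} can be found in polynomial time, since the separators of \cite{LT} can. For a connected diagram with $c\ge1$ it has at most $4c$ strands.

\item Tying bands in the Borromean pattern changes no linking numbers. So $K_\Gamma$ has the same Seifert matrix as the connected sum $K_0$, whose braid length is $O(n)$. No invariant of the Seifert form could prove the lower bound.

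\item The orientation of the braid plays no part in Statement 3. The lower bound holds equally for the unoriented knot.
\end{enumerate}

Several ingredients come from earlier work. From \cite{KM,Ma} we took the strategy of storing a graph in an invariant and then charging every diagram for it; the bracket itself is not used. De Mesmay, Schaefer and Sedgwick \cite{MSS} store a graph in a classical link by means of linking numbers, which are not available for a knot. Spheres meeting a knot in few points were used in \cite{MPSS} to bound the treewidth of diagrams.

The realization of cubic forms by Borromean rings goes back to Sullivan \cite{Su}. Statement 4 is close to an argument of Flores, Kahrobaei and Koberda \cite{FKK}, who recover the expansion of a graph from the cup product of its right-angled Artin group. The passage from a rectangular diagram to a closed braid in Statement 1 is a two-sided version of Cromwell's construction \cite{Cr}. Diao, Ernst and Yu \cite{DEY} used a closed curve through a diagram to obtain a bound of order $c^{3/2}$ for ropelength.

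\smallbreak

Two questions are left open. Vogel's algorithm keeps the number of Seifert circles fixed, and ours does not. Can the length $O(c^{3/2})$ be achieved on no more strands than the given diagram has Seifert circles? Also, we have not arranged for the knots $K_\Gamma$ to be alternating. Is the exponent $3/2$ attained by alternating knots?

\end{document}
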